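\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\PW}{\mathrm{PW}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{co}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{exem}{Example}

\title{Classification of globally hyperbolic homogeneous\\ Einstein Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
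\maketitle

\begin{abstract}
We classify globally hyperbolic homogeneous Einstein Lorentzian manifolds in every dimension, with no assumption on the group, the isotropy or geodesic completeness. The Ricci-flat ones are covered by Minkowski space or by explicit plane waves. The others are locally products of de Sitter space with a compact Einstein manifold, or rotating Nariai spaces.
\end{abstract}

\section{Introduction}

The shape of a homogeneous Riemannian Einstein manifold is dictated by the sign of its Einstein constant $\la$. It is compact if $\la>0$, flat if $\la=0$ by the theorem of Alekseevskii and Kimelfeld \cite{AK}, and a standard solvmanifold if $\la<0$ (see \cite{Heber,Lauret,BL}).

The Lorentzian picture is much less orderly, even on nilpotent Lie groups. Boucetta and Tibssirte \cite{BT1} described the Einstein metrics with degenerate center by double extensions. In \cite{BT2} they classified the $3$-step case with one-dimensional nondegenerate center, which gives Ricci-flat metrics in dimensions $6$ and $7$, and raised the problem of finding a general pattern. Conti and Rossi \cite{CR} found nilpotent examples with $\la\neq0$. For arbitrary groups the classical results concern dimension four, where a homogeneous Ricci-flat metric is a plane wave or the Petrov solution \cite[Chapter 12]{Exact}.

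The nonabelian nilpotent examples with nondegenerate center all contain closed timelike curves. Indeed, their derived ideal is Lorentzian \cite[Corollary 3.3]{BT1}, and an open subsemigroup of a connected nilpotent Lie group which meets the commutator subgroup is the whole group \cite[Chapter V]{HHL}. This points to a difference between the two signatures. In a homogeneous Riemannian manifold minimizing geodesics always exist. The Lorentzian condition which provides maximizing geodesics is global hyperbolicity, and it does not follow from homogeneity. We show that under this one condition the classification problem can be solved for all groups, in all dimensions and for all $\la$.

Two families appear. Let $K$ be a real $m\times m$ matrix with symmetric part $S$. We denote by $\PW_K$ the plane wave
\begin{equation}\label{PW}
2\,du\,dv+|u^K dy|^2,\qquad (u,v,y)\in(0,\infty)\times\R\times\R^m .
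\end{equation}
This is a left-invariant metric on the group with Lie algebra $\R e\oplus\R\ell\oplus\R^m$, where $[e,\ell]=\ell$, $[e,y]=Ky$, and $e,\ell$ are null vectors orthogonal to $\R^m$ with $\langle e,\ell\rangle=1$.

Next, let $(N,g_N)$ be a compact homogeneous Riemannian manifold with a nonzero Killing field $X$ of constant length such that $\Ric_N=\la g_N+\frac12X^\flat\otimes X^\flat$. Put $a=\la-\frac12|X|^2$. Let $(\Sigma_a,g_a)$ be the complete simply connected Lorentzian surface of curvature $a$, and let $\beta$ be a primitive of its area form. When $a\geq0$ we call $\Sigma_a\times N$, with the metric
\begin{equation}\label{RN}
g_a+g_N+2\,\beta\,X^\flat+|X|^2\beta^2,
\end{equation}
a \emph{rotating Nariai space}.

\begin{theo}\label{main}
Let $(M,g)$ be a simply connected, globally hyperbolic, homogeneous Lorentzian manifold of dimension $n=m+2\geq3$ with $\Ric=\la g$. Then $\la\geq0$, and the following hold.
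\begin{enumerate}
\item[(i)] If $\la=0$, then $M$ is isometric to Minkowski space or to $\PW_K$ with $\tr S^2=\tr S$.
\item[(ii)] If $\la>0$, then $M$ is locally isometric to a rotating Nariai space or to a product $\mathrm{dS}_r\times N$, $2\leq r\leq n$. Here $\mathrm{dS}_r$ is de Sitter space, $N$ is a compact homogeneous Riemannian manifold or a point, and both factors have Einstein constant $\la$.
\end{enumerate}
Conversely, all these spaces are globally hyperbolic, homogeneous and Einstein.
\end{theo}

The hypotheses pass to the universal cover, so simple connectedness is no restriction. Part (i) is a Lorentzian Alekseevskii--Kimelfeld theorem. The examples at the end of the paper show that it fails for stably causal manifolds. The models themselves are known: see \cite{BO} for homogeneous plane waves, and \cite{KL} for the metrics \eqref{RN}, which are near-horizon geometries. What we prove is that there are no others.

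The central step is to find one totally geodesic null hypersurface in $M$. Galloway's null splitting theorem \cite{Gal} produces such a hypersurface from a null line when all null geodesics are complete. A recent version \cite[Theorem 5.1]{Bartnik} assumes timelike completeness instead. Neither applies here, since $\PW_K$ and the flat chart of de Sitter space are both timelike and null incomplete. We first prove a version which needs only one complete null line. When no such line exists, we show that null geodesics are exponentially redshifted exactly where the modular function of the isometry group increases. Global hyperbolicity then forces the modular function to be a time function, and the hypersurface appears as a cosmological horizon. Once it is found, $M$ splits or is a Kundt spacetime, and the Einstein equations can be solved.

\paragraph{Outline of the paper} Section 2 fixes notation and states the results which we quote. Section 3 proves the existence of a totally geodesic null hypersurface (Theorem \ref{hyp}). Section 4 derives the classification from it and closes with examples.

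\section{Preliminaries}

We write $g=\langle\,,\rangle$, and products of $1$-forms are symmetrized. The letters $c,C$ denote positive constants which may change from line to line. We use the notation of \cite{BEE} for causality. In a globally hyperbolic spacetime the Lorentzian distance $d$ is finite, continuous and realized by geodesics. The set $J^+(A)\cap J^-(B)$ is compact when $A$ and $B$ are, and inextendible causal curves are properly embedded. A \emph{null line} is an inextendible achronal null geodesic. It has no conjugate points.

Let $\ell$ generate a null hypersurface of an Einstein manifold, with $\nabla_\ell\ell=\kappa\ell$, second fundamental form $B$ and expansion $\theta=\tr B$. The Raychaudhuri equation reads
\begin{equation}\label{ray}
\ell(\theta)=\kappa\theta-|B|^2 .
\end{equation}
In particular the hypersurface is totally geodesic if $\theta\equiv0$.

\begin{Le}\label{push}
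Let $\eta$ be a future null geodesic from $x$ to $y$. Let $x_\delta,y_\delta$ be curves through $x,y$ whose initial velocities satisfy $\langle \dot y_0,\eta'\rangle<\langle\dot x_0,\eta'\rangle$. Then $x_\delta\ll y_\delta$ for small $\delta>0$.
\end{Le}
\begin{proof}
Take a variation of $\eta$ with these endpoints whose variation field $V$ makes $\langle V,\eta'\rangle$ affine. The derivative in $\delta$ of the squared speed is the negative constant $2\langle V,\eta'\rangle'$.
\end{proof}

Let $M$ be globally hyperbolic, $f=d(\cdot,q)$, and $\gamma$ a unit speed maximizing geodesic from $x\ll q$ to $q$. For $0<s_1<f(x)$, the function $\hat f=d(\cdot,\gamma(s_1))+f(x)-s_1$ is smooth near $x$. It satisfies $\hat f\leq f$, $\hat f(x)=f(x)$, $\nabla\hat f(x)=\gamma'(0)$ and $\Hess\hat f(\gamma'(0),\cdot)=0$. By the second variation formula, every field $V\perp\gamma'$ with $V(s_1)=0$ satisfies
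\begin{equation}\label{index}
\Hess\hat f(V(0),V(0))\geq-\int_0^{s_1}\big(|V'|^2-\langle R(V,\gamma')\gamma',V\rangle\big)\,ds .
\end{equation}

A \emph{future horizon} is a closed achronal topological hypersurface ruled by future inextendible null geodesics. We need the equality case of the area theorem, see \cite[Theorems 1.1(b), 1.2, 6.1 and Proposition 4.17]{CDGH}.

\begin{theo}[\cite{CDGH}]\label{area}
Let $\cH$ be a future horizon with future complete generators in an Einstein spacetime. Let $S_0,S_1$ be its intersections with two disjoint smooth achronal spacelike hypersurfaces. If $S_0\subset J^-(S_1)$ and $S_0,S_1$ have the same finite area, then $(J^+(S_0)\setminus S_0)\cap(J^-(S_1)\setminus S_1)$ is a smooth totally geodesic null hypersurface.
\end{theo}

\begin{theo}[{\cite[Theorem 2]{KWW}}]\label{split}
Let $N$ be a complete Riemannian manifold with a complete vector field $X$ such that $\Ric_N+\frac12\mathcal L_Xg_N-\frac12X^\flat\otimes X^\flat\geq0$. Then $N=\R^k\times N_0$ isometrically, $N_0$ contains no line, and $X$ is tangent to $N_0$.
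\end{theo}

Finally, a simply connected flat homogeneous Lorentzian manifold is Minkowski space or the half-space $\PW_0$ bounded by a null hyperplane \cite{DI}.

\section{Totally geodesic null hypersurfaces in homogeneous Einstein spacetimes}

From now on $M$ is as in Theorem \ref{main}, $G$ is the identity component of its isometry group, and $\g$ is the Lie algebra of $G$, viewed as Killing fields. The isotropy group $G_p$ is connected because $M$ is simply connected.

\begin{theo}\label{hyp}
$M$ contains a totally geodesic null hypersurface.
\end{theo}

If $G_p$ is noncompact this is known: the graphs of a divergent sequence in $G_p$ converge to a totally geodesic submanifold of $M\times M$, which projects onto such a hypersurface. The observation goes back to D'Ambra and Gromov; see \cite{Zeghib,MZ}.

For the rest of this section we therefore assume that $G_p$ is compact. There is then an invariant future unit timelike field $T$, and $h=g+2T^\flat\otimes T^\flat$ is a complete invariant Riemannian metric. The tensors $\nabla T$ and $R$ are bounded for $h$. The \emph{energy} of a future causal vector is $e(w)=-\langle w,T\rangle$, and $|w|_h\leq\sqrt2\,e(w)$.

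\begin{pr}\label{line}
If $M$ contains a complete null line, then it contains a totally geodesic null hypersurface.
\end{pr}

\begin{proof}
Let $\eta:\R\to M$ be the line and $o=\eta(0)$. Choose Gaussian coordinates $g=-dt^2+g_t$ near $o$, with slices $\Sigma_t$ and $o\in\Sigma_0$. We only use the boundedness of $\nabla T$ and $R$, so we may modify $T$ on a compact set and assume $T=\partial_t$ near $o$. We normalize $e(\eta'(0))=1$.

\emph{Step 1: two Hessian estimates.} Let $f,\gamma,\hat f$ be as in \eqref{index} and $e=e(\gamma')\geq1$. Then $|e'|\leq Ce^2$. The field $V_0=T/e-\gamma'$ is orthogonal to $\gamma'$ and satisfies
\[
|V_0|^2=1-e^{-2},\qquad |V_0'|_h\leq C,\qquad |\langle R(V_0,\gamma')\gamma',V_0\rangle|\leq C .
\]
Apply \eqref{index} to $(1-s/s_1)V_0$ with $1/s_1=1+1/f(x)$. At $x$ we obtain
\begin{equation}\label{HT}
\Hess\hat f(T,T)\geq-e^2\big(1/f+C_0\big)
\end{equation}
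with a fixed constant $C_0>0$.

Now suppose $f(x)\geq2$ and $e(0)\geq4$. As $|(1/e)'|\leq C$, we have $e\geq2$ on $[0,s_1]$ for a fixed $s_1\leq1$. Let $E_1,\dots,E_m$ be an orthonormal frame of $\Pi=\{T,\gamma'\}^\perp$ with $\langle E_i',E_j\rangle=0$. Then $E_i'$ is a multiple of $V_0$ and $\langle E_i',V_0\rangle=-\langle E_i,V_0'\rangle$, so $|E_i'|\leq C$. The Einstein equation gives
\[
\sum_i\langle R(E_i,\gamma')\gamma',E_i\rangle=-\la-|V_0|^{-2}\langle R(V_0,\gamma')\gamma',V_0\rangle\geq-C .
\]
Hence \eqref{index}, applied to the fields $(1-s/s_1)E_i$, yields
\begin{equation}\label{HP}
\tr_\Pi\Hess\hat f\geq-C .
\end{equation}
The point is that this bound does not depend on $e$.

\emph{Step 2: two sets which touch at $o$.} Put $f_k=d(\cdot,\eta(k))$ and $f_k^-=d(\eta(-k),\cdot)$. Pass to a subsequence along which both converge in $[0,\infty]$ on a countable dense set. Define
\[
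\cP=I^-\big(\{x: f_k(x)\to\infty\}\big),\qquad \cF=I^+\big(\{x: f_k^-(x)\to\infty\}\big).
\]
These open sets are disjoint because $\eta$ is achronal. Since $f_k$ is nonincreasing to the future, $f_k\to\infty$ on $\cP$. Using the dense set we also get
\begin{equation}\label{star}
x_j\to x,\quad k_j\to\infty,\quad f_{k_j}(x_j)\to\infty\qquad\Longrightarrow\qquad I^-(x)\subset\cP .
\end{equation}

Let $o_t$, for small $t\geq0$, be the integral curve of $-T$ from $o$. It is a geodesic. Define $\Phi$ by $\Phi(0)=0$ and $\Phi'(r)=r\exp(C_0r)$. By \eqref{HT}, at each $t>0$ the continuous function $\Phi(f_k(o_t))$ has a lower support function with nonnegative second derivative. So it is convex, and it vanishes at $t=0$. The variation used in Lemma \ref{push} gives $f_k(o_t)^2\geq2kt+o(t)$. Since $\Phi(r)\geq r^2/2$, convexity gives $\Phi(f_k(o_t))\geq kt$. Therefore $I^-(o)\subset\cP$. Likewise $I^+(o)\subset\cF$, and so $o\in\partial\cP\cap\partial\cF$.

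\emph{Step 3: generators.} Let $x\in\partial\cP$ be near $o$, and let $x_j,k_j$ be any sequences as in \eqref{star}. Such sequences exist. Let $\gamma_j$ maximize from $x_j$ to $\eta(k_j)$, with initial energy $e_j$, and let $w$ be a limit of $\gamma_j'(0)/e_j$. For a small fixed $r_0$ we have $f_{k_j}(\gamma_j(r_0/e_j))\geq f_{k_j}(x_j)-r_0$. Thus \eqref{star} gives
\begin{equation}\label{gen}
I^-(\exp_x r_0w)\subset\cP .
\end{equation}
As $x\notin\cP$, the vector $w$ is null. In particular $e_j\to\infty$.

By \eqref{gen}, the intersection of $\cP$ with the slice through $x$ contains a coordinate ball of uniform radius with $x$ on its boundary. The same holds for $\cF$. The two balls at $o$ are disjoint, hence tangent. Choose coordinates $(y,z)\in\R^m\times\R$ on $\Sigma_0$ in which they are tangent to $z=0$, with the ball of $\cP$ below. The balls of $\cP$ at nearby boundary points avoid the ball of $\cF$ at $o$, so their normals are almost vertical, and similarly for $\cF$. Consequently, near $o$,
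\[
\cP\cap\Sigma_0=\{z<\varphi_1(y)\},\qquad \cF\cap\Sigma_0=\{z>\varphi_2(y)\},
\]
where $\varphi_1$ is semiconvex, $\varphi_2$ is semiconcave, $\varphi_1\leq\varphi_2$ and $\varphi_1(0)=\varphi_2(0)$.

\emph{Step 4: the expansions.} For a smooth graph $z=\varphi(y)$ with downward unit normal $\nu$, the expansion along $T+\nu$ is an elliptic expression
\[
\theta[\varphi]=a^{ij}(y,\varphi,D\varphi)\,\partial_{ij}\varphi+b(y,\varphi,D\varphi).
\]
Suppose that $\varphi\geq\varphi_1$ near $y_0$, with equality only at $y_0$. We claim that $\theta[\varphi](y_0)\geq0$.

Put $x=(y_0,\varphi_1(y_0))$. Choose points of $\cP\cap\Sigma_0$ tending to $x$, and $k_j\to\infty$ with $f_{k_j}\geq j$ at the $j$-th point. Let $x_j$ maximize $z-\varphi(y)$ on the part of $\{f_{k_j}\geq j\}$ which lies in a small compact neighborhood of $x$ in $\Sigma_0$. Limit points of $x_j$ lie in $\overline\cP$ by \eqref{star}, so $x_j\to x$. By Step 3, $e_j\to\infty$. Let $\hat f$ be the support function at $x_j$ for which \eqref{HP} holds. Along $\Sigma_0$ we have $\nabla\hat f=eT+\sqrt{e^2-1}\,\nu$, where $\nu$ is the unit normal of the level sets of $\hat f$. So at $x_j$
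\[
e_j\tr_\Pi\nabla T+\sqrt{e_j^2-1}\,\tr_\Pi\nabla\nu\geq-C .
\]
The level set through $x_j$ therefore has expansion at least $-C/e_j$. It touches a vertical translate of the graph of $\varphi$ from below. Letting $j\to\infty$ proves the claim.

By Alexandrov's theorem, $\theta[\varphi_1]\geq0$ almost everywhere. Reversing time gives $\theta[\varphi_2]\leq0$ almost everywhere.

\emph{Step 5: the maximum principle.} We argue as in \cite{AGH}. The semiconcave function $\psi=\varphi_2-\varphi_1\geq0$ satisfies almost everywhere
\[
a^{ij}\partial_{ij}\psi\leq C\,(1+|D^2\varphi_1|)\,(\psi+|D\psi|)
\]
with uniformly elliptic coefficients. Suppose $\psi$ does not vanish identically near $0$. Then it is positive on a small ball $B(y_0,r)$ and has a zero on its boundary. Put $\zeta=\delta\big(\exp(-A|y-y_0|^2)-\exp(-Ar^2)\big)$. For small $\delta$, the minimum of $\psi-\zeta$ on $r/2\leq|y-y_0|\leq2r$ is attained at an interior point $y_1$, where $\psi\leq\zeta$. By Jensen's lemma \cite[Appendix]{CIL}, the inequality above holds at points tending to $y_1$ at which $D\psi-D\zeta\to0$ and $D^2\psi\geq D^2\zeta-o(1)$. At these points $-C\leq D^2\varphi_1=D^2\varphi_2-D^2\psi\leq C$, provided $\delta$ is small in terms of $A$. So $a^{ij}\partial_{ij}\zeta\leq C(\zeta+|D\zeta|)$ at $y_1$, with $C$ independent of $A$. This is false for large $A$.

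Thus $\varphi_1=\varphi_2$ near $0$. This function is $C^{1,1}$ and solves $\theta=0$, so it is smooth. Let $\cH$ be the null hypersurface swept out, for small $t>0$, by the geodesics which leave its graph in the direction $T+\nu$. It lies in $\overline\cP$ by \eqref{gen}, and in $\overline\cF$ because $\overline\cF$ is a future set. Hence $\cP$ and $\cF$ are locally its two sides. Step 4, applied on each slice $\Sigma_t$, shows that its expansion vanishes. By \eqref{ray}, $\cH$ is totally geodesic.
\end{proof}

We now assume that $M$ has no complete null line. Parametrize null geodesics by a parameter $\sigma$ for which the velocity has energy $1$. Inextendible null geodesics are then defined for all $\sigma\in\R$. Let $\e(\sigma)$ be the logarithm of the energy in an affine parameter $s$, so that $ds=\exp(-\e)\,d\sigma$ and $|\dot\e|\leq C$. We say that a null segment is \emph{redshifted} if it is achronal and
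\begin{equation}\label{red}
\e(\sigma)-\e(\sigma')\geq c_1(\sigma'-\sigma)-C_1\qquad\text{for all }\sigma\leq\sigma',
\end{equation}
where $c_1,C_1$ are the constants given by the next lemma. It is \emph{blueshifted} if it is redshifted for the opposite time orientation.

\begin{Le}\label{valley}
There are $c_1,C_1>0$ such that every achronal null segment consists of a redshifted segment followed by a blueshifted one.
\end{Le}

\begin{proof}
There is $L$ such that on every achronal null segment defined on $[\sigma-L,\sigma+L]$, the function $\e$ exceeds $\e(\sigma)+1$ somewhere. Otherwise, translating by $G$ and passing to a limit, we would find a null line on which $\e$ is bounded above, and it would be complete. Iterate this property until an endpoint is within distance $L$. For $\sigma_1\leq\sigma\leq\sigma_2$ in an achronal segment, this gives
\[
\e(\sigma)\leq\max\{\e(\sigma_1),\e(\sigma_2)\}-L^{-1}\min\{\sigma-\sigma_1,\sigma_2-\sigma\}+C .
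\]
Cut the segment at a minimum point $\sigma_0$ of $\e$. For $\sigma\leq\sigma'\leq\sigma_0$, let $\sigma''$ be the midpoint of $[\sigma,\sigma']$. The inequality for the triples $(\sigma,\sigma'',\sigma_0)$ and $(\sigma'',\sigma',\sigma_0)$ gives \eqref{red}. The second part is treated in the same way.
\end{proof}

Fix an $\Ad(G_p)$-invariant Euclidean norm on $\g$. At the point $\phi p$, $\phi\in G$, we measure $Z\in\g$ by $|\Ad(\phi^{-1})Z|$. This norm is uniformly equivalent to $|Z|_h+|\nabla Z|_h$ at that point. Put
\[
\mu(\phi p)=\log|\det\Ad(\phi^{-1})| .
\]
The differential $d\mu$ is $G$-invariant, and $\mu$ does not depend on $T$ or on the time orientation.

\begin{Le}\label{modular}
On every redshifted segment, $\mu(\sigma')-\mu(\sigma)\geq c(\sigma'-\sigma)-C$ for $\sigma\leq\sigma'$. On every blueshifted segment the same holds for $-\mu$.
\end{Le}

\begin{proof}
By time reversal it suffices to treat redshifted segments. Lift null geodesics horizontally to $G$, using a reductive decomposition. This defines a flow on the sphere of null vectors of energy $1$ at $p$, on which $\dot\e$ and $\dot\mu$ are continuous functions. If the lemma fails, there are arbitrarily long redshifted segments on which $\dot\mu$ has average at most $c_1/2$. Their empirical measures accumulate on an invariant measure carried by redshifted null lines. Choose an ergodic component with
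\[
\int\dot\mu\leq c_1/2,\qquad\text{and put}\quad\kappa=-\int\dot\e\geq c_1 .
\]
Let $\eta$ be a generic line for this measure. By \eqref{red} it is future complete and past incomplete. The number $\int\dot\mu$ is the exponential growth rate of volume in $\g$ along $\eta$. We show that it is at least $\kappa$, which is a contradiction.

Let $\mathcal J$ be the $2m$-dimensional space of Jacobi fields with values in $\eta'^\perp/\R\eta'$, with the norms $|J|+|dJ/d\sigma|$. By Oseledets' theorem it has Lyapunov exponents $x_1\leq\dots\leq x_{2m}$. The symplectic form $\exp(\e)\,(\langle J_1,\dot J_2\rangle-\langle\dot J_1,J_2\rangle)$ is constant along $\eta$. Hence $x_i+x_{2m+1-i}=\kappa$, so that $x_{m+1}>0$, and some Lagrangian subspace has volume growth rate $x_1+\dots+x_m$. Let $J$ be the corresponding matrix solution. Since $\eta$ has no conjugate points, $\det J$ has finitely many zeros by Sturm comparison. After the last one, $\theta=\frac{d}{ds}\log|\det J|$ satisfies $d\theta/ds\leq-\theta^2/m$ for all larger $s$. This forces $\theta\geq0$, and thus $x_1+\dots+x_m\geq0$. It follows that every subspace of $\mathcal J$ of dimension at least $m$ has nonnegative volume growth rate.

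Now consider $\g''\subset\g'\subset\g$, where $\g'$ is the kernel of the conserved momentum $Z\mapsto\langle Z,d\eta/ds\rangle$ and $\g''$ consists of the fields tangent to $\eta$ everywhere.
\begin{itemize}
\item The momentum has norm comparable to $\exp(\e)$. So $\g/\g'$ has growth rate $\kappa$.
\item The space $\g'/\g''$ embeds in $\mathcal J$, with uniformly bounded norm along $\eta$. Its dimension is at least $m$ by transitivity. So its volume growth rate is nonnegative.
\item The group generated by $\g''$ acts affinely on the half-line $\eta$, hence by dilations. If this action is nontrivial, the group is transitive on $\eta$ with compact kernel. It is then unimodular, and volume in $\g''$ is constant. If the action is trivial, $\g''$ lies in the isotropy algebra of every point of $\eta$. On isotropy algebras the squared norm is uniformly equivalent to minus the Killing form of $\g$, which does not depend on the point. In both cases the rate is $0$.
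\end{itemize}
Adding the three rates gives $\int\dot\mu\geq\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp}]
We may assume that $G_p$ is compact and that there is no complete null line. We distinguish four cases according to the invariant field $\nabla\mu$.

\emph{Case 1: $\nabla\mu=0$.} By Lemmas \ref{valley} and \ref{modular}, achronal null segments have bounded length. So $\partial J^+(p)$ is compact, and projection along $T$ maps it homeomorphically onto a Cauchy hypersurface. Let $G_c\supset G_p$ be a maximal compact subgroup of $G$, with Lie algebra $\kk$. Then $M$ is homotopy equivalent both to $G_c/G_p$ and to a closed $(n-1)$-manifold. Thus $\kk$ has codimension one, and $\g=\kk\oplus\R Z$ with $Z$ central. The orbits of $G_c$ are compact simply connected hypersurfaces. They are spacelike, since otherwise an orbit of a one-parameter subgroup would be an imprisoned causal curve. Write $Z=b\nu+Y$, with $\nu$ their unit normal, $b\neq0$ constant and $Y$ tangent. Their second fundamental form $\mathrm{II}=-\frac1{2b}\mathcal L_Yg$ is divergence free by the Codazzi equation. Integration by parts gives $\mathrm{II}=0$. Then $\nu$ is parallel, $\la=0$, and the orbits are flat by \cite{AK}. This is impossible for a compact simply connected manifold.

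\emph{Case 2: $\nabla\mu$ is null and nonzero.} The level sets of $\mu$ are null hypersurfaces. For the generator $\nabla\mu$, the expansion is constant and $\kappa=0$ in \eqref{ray}. So they are totally geodesic.

\emph{Case 3: $\nabla\mu$ is spacelike.} Choose $T$ orthogonal to $\nabla\mu$, and an invariant past timelike field $Y$ with $d\mu(Y)=1$. Fix $q$ with $\mu(q)=0$ and let $p_t$ be the integral curve of $-T$ from $q$. For $t>0$, let $\bar\mu(t)>0$ be the maximum of $\mu$ on the compact set $J^+(p_t)\cap J^-(q)$. This is a finite nondecreasing function of $t$.

Let $z$ be a maximum point. Then $z\notin I^+(p_t)$, since otherwise we could move $z$ along $Y$. So an achronal null segment $\eta$ joins $p_t$ to $z$. Its length is at least $c\bar\mu(t)$. Its blueshifted part has bounded length by Lemma \ref{modular}, because $\mu|_\eta$ is maximal at $z$. Hence the ratio of the energies of $\eta'$ at $p_t$ and at $z$ is at least $c\exp(c\bar\mu(t))$. By Lemma \ref{push}, when $p_t$ is replaced by $p_{t+\delta}$ we can move $z$ along $Y$ for a time $c\exp(c\bar\mu(t))\,\delta$ and stay in $J^+(p_{t+\delta})\cap J^-(q)$. Therefore $\bar\mu'\geq c\exp(c\bar\mu)$ almost everywhere. The bounded nondecreasing function $-\exp(-c\bar\mu)$ then has derivative at least $c^2$ almost everywhere on $(0,\infty)$, which is absurd.

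\emph{Case 4: $\nabla\mu$ is timelike.} Orient time so that $\mu$ increases to the future. Let $t$ be the positive multiple of $\mu$ with unit gradient, and take $T=-\nabla t$. The level sets $\Sigma_t$ are Cauchy hypersurfaces because $h$ is complete. They are noncompact, since otherwise $G$ would have a compact normal subgroup of codimension one and would be unimodular. By Lemma \ref{modular}, blueshifted segments have bounded length. So along every achronal null geodesic the energy decays exponentially in $t$, with uniform constants. In particular, future inextendible achronal null geodesics are future complete.

The integral curve $\gamma$ of $T$ through $p$ is the orbit of a one-parameter subgroup $\psi_t$ of $G$. Put $\cP=I^-(\gamma)$. We claim that $\cP\cap\Sigma_0$ is bounded. Let $x\in\cP\cap\Sigma_0$, and let $\rho(t)$ be the distance in $\Sigma_0$ from $x$ to the compact set $J^-(\gamma(t))\cap\Sigma_0$. The function $\rho$ is nonincreasing and right continuous. Let $t_1$ be its first zero. For $0<t\leq t_1$, a nearest point $z$ is not in $I^-(\gamma(t))$, so it is joined to $\gamma(t)$ by an achronal null segment. Move $\gamma(t)$ to $\gamma(t-\delta)$, and move $z$ within $\Sigma_0$ in the spatial direction of this segment. Lemma \ref{push} gives
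\[
\rho(t-\delta)\leq\rho(t)+C\exp(-ct)\,\delta\qquad\text{for small }\delta>0 .
\]
So $\rho$ is continuous and $\rho(0)\leq C/c$, which proves the claim.

The boundary $\cH=\partial\cP$ is a future horizon with future complete generators. Its sections $S_t=\cH\cap\Sigma_t$ are compact and nonempty, and $S_t=\psi_t(S_0)$. So they all have the same area, which is finite by the coarea inequality on the Lipschitz hypersurface $\cH$. Each generator through $S_0$ reaches $S_1$. Theorem \ref{area} now gives the desired hypersurface.
\end{proof}

\section{Homogeneous Einstein spacetimes with a totally geodesic null hypersurface}

The isotropy is now arbitrary. We first note that $\la\geq0$. If $\la<0$, then $\Ric(w,w)=-\la>0$ for unit timelike $w$, so $d$ is bounded by the Lorentzian Myers theorem \cite{BEE}. But $d(p,\phi^kp)\geq k\,d(p,\phi p)$ for any $\phi\in G$ with $p\ll\phi p$.

The next dichotomy follows ideas of Zeghib \cite{Zeghib}. For three-dimensional Lie groups compare \cite[Theorem 4.1]{MBZ}.

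\begin{pr}\label{dich}
Either $M$ has a $G$-invariant foliation by totally geodesic null hypersurfaces, or $M$ is locally the product of a Lorentzian manifold of constant curvature and dimension $r\geq2$ with a homogeneous Riemannian manifold.
\end{pr}

\begin{proof}
By Theorem \ref{hyp} we can choose an invariant distribution $E$, of minimal rank $r$, which contains the normal line of some totally geodesic null hypersurface at each of its points. Let $\mathcal C_x\subset E_x$ be the set of normals at $x$ of all hypersurfaces with this property. By minimality, $\mathcal C_x$ spans $E_x$. If $r=1$, then $E^\perp$ is tangent to the required foliation. Assume $r\geq2$, so that $E$ is Lorentzian and $D=E^\perp$ is spacelike.

For $Y\in D$ let $A_YZ$ be the $E$-component of $\nabla_ZY$. If $\ell\in\mathcal C_x$ and $Z\perp\ell$, then $\nabla_Z\ell\in\R\ell$ along the hypersurface, so $A_YZ\perp\ell$. Taking $Z\in D$ shows that $D$ is totally geodesic. Taking $Z\in E$ shows that $\ell$ is a common eigenvector of the adjoints of the $A_Y|_E$. There are finitely many common eigenspaces. They define invariant distributions since $G_p$ is connected, and the normal of a connected hypersurface stays in one of them. By minimality, $A_Y|_E=\langle\xi,Y\rangle\mathrm{Id}$ for an invariant field $\xi\in D$.

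So $E$ is umbilic, and locally $g=g_D+\exp(2\varphi)g_E$, where $\xi$ is the $D$-gradient of $\varphi$ (see \cite{PR}). For coordinate fields $Y\in D$ and $Z\in E$ we have $0=\Ric(Y,Z)=-(r-1)ZY\varphi$. We may thus take $\varphi$ to be a function on the leaf of $D$. Then $\Ric_D=\la g_D+r(\Hess\varphi+d\varphi^2)$. Since $|d\varphi|$ and $\Delta\varphi$ are constant, Bochner's formula gives
\[
0=|\Hess\varphi|^2+\la|\xi|^2+r|\xi|^4 .
\]
Hence $\xi=0$, and the metric is locally a product. The leaves of $D$ are homogeneous under their stabilizers.

Let $\ell,\ell'\in\mathcal C_x$ be independent. We have $R(\ell,\cdot,\cdot,\cdot)=0$ on $\ell^\perp$. Together with $\Ric(\ell,\ell^\perp)=0$ this gives $R(\ell,\ell',\ell,\ell^\perp)=0$. So in a null frame, every component of $R$ with more entries $\ell$ than $\ell'$ vanishes. The same holds with $\ell$ and $\ell'$ exchanged. Thus $R$ is annihilated by the boost $\ell\wedge\ell'$. These boosts span $\mathfrak{so}(E_x)$, so the leaves of $E$ have constant curvature.
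\end{proof}

We now study the first alternative. Replace $G$ by its universal cover, and let $L$ be the normal line field of the foliation. The leaf through $p$ is an orbit of a connected subgroup $G_1$ of codimension one, with Lie algebra $\g_1$. By Lie's classification, the quotient of $\g$ by the largest ideal contained in $\g_1$ is $\R$, $\mathfrak{aff}(\R)$ or $\mathfrak{sl}(2,\R)$. It follows that $G_1$ is closed and that the leaf space $G/G_1$ is a line. Let $u$ be a coordinate on it, increasing to the future.

The integral curves of $L$ are closed subsets of $M$. So the stabilizer $G_L$ of the curve through $p$ is closed, and $M\to Q=G/G_L$ is a bundle with fibre $\R$. Since the leaves are totally geodesic, $g$ induces Riemannian metrics on the level sets of $u$ in $Q$. They are all isometric to the simply connected homogeneous manifold $(N,g_N)$, where $N=G_1/G_L$.

Let $v$ be the flow parameter of $\nabla u$, measured from a section of $M\to Q$. It identifies $M$ with an open subset of $Q\times\R$, and $-\partial_v$ is future directed. By the Einstein equations for Kundt metrics \cite[(20)--(25)]{PZ},
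\begin{equation}\label{kundt}
g=2\,du\,dv+2v\,du\,\omega+Av^2du^2+q,
\end{equation}
where $\omega$ is a $1$-form and $q$ a symmetric tensor on $Q$. On the level sets of $u$ they restrict to $X^\flat$ and $g_N$, with
\begin{equation}\label{NH}
\Ric_N+\tfrac12\mathcal L_Xg_N-\tfrac12X^\flat\otimes X^\flat=\la g_N,\qquad A=\la+\tfrac12|X|^2-\tfrac12\dv X .
\end{equation}
The field $X$ is $G$-invariant, because $\nabla_Y\nabla u=\frac12X^\flat(Y)\nabla u$ for $Y\perp L$.

By Theorem \ref{split}, $N=\R^k\times N_0$ with $X$ tangent to $N_0$. The factor $N_0$ is homogeneous and has no line, so it is compact. The constant $\dv X$ therefore vanishes. If $\la>0$, then \eqref{NH} forces $k=0$.

\begin{Le}\label{ageq}
The constant $a=A-|X|^2=\la-\frac12|X|^2$ is nonnegative.
\end{Le}

\begin{proof}
The group $G_L$ acts transitively and affinely on a fibre of $M\to Q$. So the fibres are unbounded in $v$, all in the same direction. Reversing time if necessary, we may assume $M\supset Q\times[0,\infty)$. The copies of $N_0$ form a $G$-invariant foliation of $Q$ with compact leaves. They are thus the fibres of a proper fibration $Q\to Q'$. Let $\mathcal K\subset Q$ be the preimage of a closed ball, and let $Z$ be a vector field on $Q$ with $du(Z)=1$.

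Suppose $a<0$ and put $V=Z-vX-\frac a4v^2\partial_v$. By \eqref{kundt}, $\langle V,V\rangle=\frac a2v^2+O(v)$ over $\mathcal K$. So $V$ is future timelike there for $v\geq v_0$, with $v_0$ large. Follow $V$ from a point $x$ with $v=v_0$ over the center of the ball. Then $v$ tends to infinity in time $4/(|a|v_0)$. The projection of the curve to $Q'$ has bounded speed, so for large $v_0$ the curve stays over $\mathcal K$. Following $-\partial_v$ shows that it lies in $J^+(x)\cap J^-(\mathcal K\times\{0\})$. This set is compact, a contradiction.
\end{proof}

If $U\in\g$ is transverse to the leaves over an interval $I$, its flow identifies the corresponding part of $Q$ with $I\times N$. Then \eqref{kundt} becomes
\begin{equation}\label{triv}
g=g_N+2\,du\,(dv+vX^\flat+W)+(Av^2+2H_1v+2H)\,du^2,
\end{equation}
where $W$ is a $u$-dependent $1$-form on $N$, and $H_1,H$ are functions on $I\times N$.

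\begin{pr}\label{pos}
If $\la>0$, then $M$ is locally isometric to $\mathrm{dS}_2\times N$ or to a rotating Nariai space.
\end{pr}

\begin{proof}
The manifold $N$ is compact and $\Ric_N$ is divergence free. Pair \eqref{NH} with $\mathcal L_Xg_N$ and integrate. Since $|X|$ is constant, we get $\mathcal L_Xg_N=0$.

The image of $G_1$ in the compact group $\mathrm{Isom}(N)$ is transitive. So is its semisimple part, as $N$ is simply connected. Lift this part to a semisimple subalgebra $\kk\subset\g_1$. It acts trivially on the leaf space, and by complete reducibility it commutes with some $U\in\g\setminus\g_1$. Use this $U$ in \eqref{triv}, with $du(U)=1$.

Since $A>0$, there is a unique translation of $v$ by a function on $Q$ which makes $H_1=0$. By uniqueness, $U$ and $\kk$ preserve the new $v$. Hence $H$ is constant, and $W$ is $\kk$-invariant and independent of $u$. Regard $W$ as a vector field. Then
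\[
g=g_2+|dx+(vX+W)du|_{g_N}^2,\qquad g_2=2\,du\,dv+(av^2+b_1v+b_0)\,du^2,
\]
with constants $b_0,b_1$. The metric $g_2$ has curvature $a$.

The preimage of a null curve of $g_2$ transverse to $\partial_v$ is a null hypersurface. Its second fundamental form is $-\frac12\mathcal L_Wg_N$. This is trace free, because $\dv W$ is constant on the compact manifold $N$. By \eqref{ray}, $W$ is a Killing field. It preserves $\Ric_N$, and hence $X$. Composing $x$ with the time-$u$ flow of $W$ therefore removes $W$.

We are left with \eqref{RN}, where $g_a=g_2$ and $\beta=v\,du$. Adding an exact form to $\beta$ amounts to a reparametrization by the flow of $X$, so the choice of primitive is irrelevant. By Lemma \ref{ageq}, $a\geq0$. If $X=0$, the metric is that of $\mathrm{dS}_2\times N$.
\end{proof}

It remains to treat $\la=0$. Lemma \ref{ageq} gives $X=0$ and $A=0$. By \eqref{NH} and \cite{AK}, $N$ is the Euclidean space $\R^m$. In \eqref{triv} we then have $\nabla du=H_1du^2$. Put $\alpha=W+H\,du$ and write $d\alpha=F+E\wedge du$, where $F$ and $E$ are $u$-dependent forms on $\R^m$. The equations $\Ric(\partial_u,\partial_i)=0$ read $\partial_iH_1+\frac12\sum_j\partial_jF_{ij}=0$, so $H_1$ is harmonic in $x$. When $H_1=0$,
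\begin{equation}\label{brink}
g=2\,du\,(dv+\alpha)+|dx|^2,\qquad \dv F=0,\qquad \dv E=\tfrac14|F|^2,
\end{equation}
where $|F|^2=\sum_{i,j}F_{ij}^2$ (see \cite[(24), (25)]{PZ}).

Suppose that in \eqref{brink} the coordinate $v$ ranges over all of $\R$. A path $x(u)$ lifts to a future null curve along which $v$ decreases by the \emph{action} $\int(\frac12|\dot x|^2+W(\dot x)+H)\,du$. If the action of a loop is nonpositive, the lift starting at $v=0$ can be continued along $-\partial_v$ back to $v=0$. Global hyperbolicity therefore implies:
\begin{itemize}
\item[$(*)$] the loops based at $0\in\R^m$ with nonpositive action, defined on subintervals of a fixed compact interval, are uniformly bounded.
\end{itemize}

\begin{Le}\label{nonab}
If $\la=0$ and $\g$ acts on the leaf space through $\mathfrak{aff}(\R)$ or $\mathfrak{sl}(2,\R)$, then $M$ is flat.
\end{Le}

\begin{proof}
On an open interval of the leaf space, choose a coordinate $u\in\R$ with $u(p)=0$ in which $\g$ induces $\partial_u$, $u\partial_u$ and possibly $u^2\partial_u$. Let $Y\in\g_1$ induce $u\partial_u$, and write $\g=\bigoplus_r\g^r$ according to the real parts $r$ of the eigenvalues of $\ad_Y$. In the Lie algebra of Euclidean motions, all $\ad$-eigenvalues are imaginary. So $\g_1\cap\g^r$ acts trivially on $N$ for $r\neq0$, and $\g^0\subset\g_1$ acts transitively on $N$.

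Choose $U\in\g^{-1}$ inducing $\partial_u$, and use it in \eqref{triv}. Let $Z\in\g^{-1}$ be tangent to the leaves. On $Q$ it is a family $Z(u)$ of Euclidean Killing fields, whose $k$-th derivative in $u$ is $\ad_U^kZ\in\g^{-1-k}$. These derivatives all vanish at $u=0$, and they vanish identically for large $k$. So $Z=0$ on $Q$. It follows that $\g^0$ normalizes $\R U$ on $Q$. The group $G^0$ generated by $\g^0$ thus acts by
\[
(u,x)\mapsto(\chi(\phi)u,\phi x),
\]
with $\chi$ a nontrivial positive character. The function $H_1$ is independent of $u$, and $H_1\circ\phi=\chi(\phi)^{-1}H_1$. If $H_1=0$, then $\phi^*d\alpha=\chi(\phi)^{-1}d\alpha$. In that case $F$ and $E$ are closed, independent of $u$, and
\[
\phi^*F=\chi(\phi)^{-1}F,\qquad \phi^*E=\chi(\phi)^{-2}E .
\]
If some $\phi$ with $\chi(\phi)\neq1$ fixes a point of $\R^m$, these relations give $H_1=0$ and then $F=E=0$. So $M$ is flat.

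Otherwise there is a smooth function $\rho$ on $\R^m$ with $\rho\circ\phi=\rho-\log\chi(\phi)$. Its gradient has constant nonzero length, so it is affine, say $\rho=bx_1$ with $b>0$. The function $H_1$ is harmonic and is a multiple of $\exp\rho$, so $H_1=0$. Moreover, the $\g^0$-component of an element of the Lie algebra of $G_L$ fixes a point of $\R^m$, so it lies in $\ker d\chi$. Thus $G_L$ preserves $\nabla u$ along its fibre, and $v$ ranges over $\R$.

The forms $F,E$ and their derivatives are $O(\exp\rho)$ and $O(\exp2\rho)$ respectively. After a translation of $v$ we may therefore take
\[
W=\int_{-\infty}^{x_1}F(\partial_1,\cdot)\,dx_1,\qquad H=\int_{-\infty}^{x_1}E(\partial_1)\,dx_1 .
\]
Then $W(\partial_1)=0$. Since $G^0$ preserves $\partial_1$, we have $|W|=w\exp\rho$ and $H=h_0\exp2\rho$ for constants $w,h_0$. The field $J_i=\sum_jF_{ij}W_j$ has divergence $\frac12|F|^2$, and $J_1=\frac12\partial_1|W|^2$. On each hyperplane $x_1=\mathrm{const}$, the field $J$ is bounded and $|F|$ is constant. Averaging over large cubes gives $|F|^2=4b^2w^2\exp2\rho$. Now \eqref{brink} gives $h_0=w^2/4$. If $w=0$, then $M$ is flat.

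Suppose $w>0$. For large $R$, put $\Lambda=\exp(bR)$ and form a loop in four steps.
\begin{enumerate}
\item Go from $0$ to $x_1=R$ with velocity $(\exp\rho)\,\partial_1$. This takes time at most $1/b$ and has action $O(\Lambda)$.
\item Follow $\dot x=-W$ for time $1/4$. The action is $-w^2\Lambda^2/16$ and the displacement is at most $w\Lambda/4$.
\item Go back to $x_1=0$ with velocity $-(\exp\rho)\,\partial_1$. The action is $O(\Lambda)$.
\item Return to $0$ along a straight line in time $1$. The action is at most $w^2\Lambda^2/32+O(\Lambda)$.
\end{enumerate}
The total time is bounded and the total action is negative for large $R$. This contradicts $(*)$.
\end{proof}

\begin{Le}\label{ab}
If $\la=0$ and $G$ acts on the leaf space by translations, then $M$ is flat or isometric to some $\PW_K$ with $\tr S^2=\tr S$.
\end{Le}

\begin{proof}
Fix $U\in\g\setminus\g_1$ and use it in \eqref{triv}. If $du$ is chosen invariant, then $H_1$ is constant. We reparametrize $u$ so that $H_1=0$. Up to scaling $U$ and reversing time, either $I=\R$ and $U=\partial_u$ on $Q$, or $I=(0,\infty)$ and $U=u\partial_u$ on $Q$. The group $G_1$ preserves $u$. So $G_L$ acts on its fibre by translations of $v$, and $M=I\times\R\times\R^m$ with the metric \eqref{brink}.

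An element $\phi\in G_1$ acts on $Q$ by $x\mapsto O(u)x+b(u)$ with $O(u)$ orthogonal. Identify $2$-forms with skew-symmetric matrices. Then $\phi^*g=g$ gives
\begin{equation}\label{rot}
\phi^*F-F=2\,O^{-1}O' .
\end{equation}
Hence the derivative $\Theta=D_xF$ is $G_1$-invariant. Since $F$ is closed and coclosed, $\Theta$ is harmonic. It is bounded on each leaf, so it is independent of $x$. By $U$-invariance, it depends on $u$ only through a scalar factor.

View $\Theta$ as a linear map $\R^m\to\mathfrak{so}(m)$, and let $\kk\subset\mathfrak{so}(m)$ be its stabilizer. Every $O(u)$ fixes $\Theta$, so $O^{-1}O'\in\kk$. By \eqref{rot}, the component of $F$ orthogonal to $\kk$ is bounded on each leaf. Thus $\Theta$ takes values in $\kk$, which means
\[
[\Theta(x),\Theta(y)]=\Theta(\Theta(x)y).
\]
In particular each $\Theta(x)$ preserves $\ker\Theta$ and its orthogonal complement. On that complement, $\langle\Theta(x)y,z\rangle$ is totally skew-symmetric. The cyclic sum of this trilinear form vanishes because $dF=0$. So the form is zero on the complement, and also when $y,z\in\ker\Theta$. Therefore $\Theta=0$.

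We now have $F=F_0$ or $F=F_0/u$, with $F_0$ constant. We remove $F$ by the substitution $x\mapsto\exp(u\Omega)x$, respectively $x\mapsto u^\Omega x$, for a suitable multiple $\Omega$ of $F_0$. The flow of $U$ then acts on $x$ by $\exp(t\Omega)$. After a translation of $v$ we have $W=0$, and $H$ is harmonic in $x$. By \eqref{rot}, elements of $G_1$ have $O'=0$, and they change $H$ only by functions which are affine in $x$. So $D_x^2H$ is harmonic and bounded on each leaf, and equals a trace free matrix $B(u)$. (For locally homogeneous pp-waves this conclusion is due to Globke and Leistner \cite{GL}.) A $u$-dependent translation of $x$ and a translation of $v$ remove the affine part of $H$. We obtain
\[
g=2\,du\,dv+\langle B(u)x,x\rangle\,du^2+|dx|^2 .
\]

The action is now quadratic. By $(*)$ it is nonnegative on loops, so $\ddot x=Bx$ has no conjugate points on $I$. Let $J_b$ be a nondegenerate matrix solution vanishing at $b$. As $b\to\sup I$, the matrices $J_b'J_b^{-1}$ converge to a symmetric solution $S(u)$ of $S'+S^2=B$, defined on all of $I$ (see \cite[Chapter XI, \S10]{Hartman}). This solution is canonical, so it is equivariant under the flow of $U$.

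If $I=\R$, then $\tr S(u)$ is constant. So $\tr S(u)^2=\tr B=0$, which gives $B=0$, and $M$ is flat. If $I=(0,\infty)$, then $S(u)=u^{-1}u^\Omega Su^{-\Omega}$ with $S=S(1)$, and $\tr B=0$ becomes $\tr S^2=\tr S$. Put $K=S-\Omega$. The matrix $J=u^\Omega u^K$ solves $J'=S(u)J$. The substitution $x=Jy$, $v=\tilde v-\frac12\langle S(u)x,x\rangle$ turns $g$ into $2\,du\,d\tilde v+|u^Kdy|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have seen that $\la\geq0$. In the product case of Proposition \ref{dich}, $M$ is flat if $\la=0$ by \cite{AK}. If $\la>0$ it is locally $\mathrm{dS}_r\times N$, with $N$ compact by Myers' theorem. The foliated case is covered by Proposition \ref{pos} and Lemmas \ref{nonab} and \ref{ab}. If $M$ is flat, it is Minkowski space or $\PW_0$ by \cite{DI}.

We turn to the converse, which is clear for Minkowski space and for $\mathrm{dS}_r\times N$. The metric \eqref{PW} is invariant under translations of $(v,y)$ and under $(u,v,y)\mapsto(tu,v/t,t^{-K}y)$. Its Ricci tensor is $u^{-2}(\tr S-\tr S^2)\,du^2$. Along future causal curves $u$ and $-v$ are nondecreasing. If $\log u-v$ stays bounded at one end of such a curve, then $u$ and $v$ converge there, with $u>0$. So does $y$, because $|\dot y|^2\leq C|\dot u\dot v|$. Hence $\log u-v$ is a Cauchy time function.

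In suitable local coordinates, \eqref{RN} is the near-horizon metric $g_N+2\,du\,(dv+vX^\flat)+Av^2du^2$. Its Einstein equations are exactly \eqref{NH} (see \cite{KL}), and they hold by assumption. The identity component of $\mathrm{Isom}(N)$ preserves $\Ric_N$, hence $X$. An orientation preserving isometry of $\Sigma_a$ changes $\beta$ by an exact form, so it lifts by means of the flow of $X$. Thus the metric is homogeneous. For $a\geq0$ the surface $\Sigma_a$ is globally hyperbolic. The projection onto it is a Lorentzian submersion with compact spacelike fibres, so a Cauchy time function of $\Sigma_a$ lifts to one on $\Sigma_a\times N$.
\end{proof}

\begin{co}
\begin{enumerate}
\item[(i)] A globally hyperbolic, geodesically complete, homogeneous Ricci-flat spacetime is flat.
\item[(ii)] A globally hyperbolic left-invariant Einstein metric on a simply connected solvable Lie group has constant nonnegative curvature or is isometric to some $\PW_K$.
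\end{enumerate}
\end{co}

\begin{proof}
In $\PW_K$ the function $u>0$ is affine along geodesics, so $\PW_K$ is incomplete. This gives (i). For (ii), suppose that $\la>0$ and the curvature is not constant. The foliations in the proof of Theorem \ref{main} are $G$-invariant. So a subgroup of the solvable group acts transitively by isometries on a compact manifold $N$ of positive dimension and positive Ricci curvature. A connected solvable group of isometries of $N$ is abelian, so $N$ would be a torus, which is impossible.
\end{proof}

The following examples show that rotating Nariai spaces exist and that global hyperbolicity is needed in Theorem \ref{main}.

\begin{exem}
Let $N=S^{2k+1}$ be the unit sphere with its Hopf fibres stretched by a factor $t>1$. Its horizontal and vertical Ricci eigenvalues are $2(k+1-t^2)$ and $2kt^2$. Take $\la=2(k+1-t^2)$, and take $X$ vertical with $|X|^2=4(k+1)(t^2-1)$. Then $a=4(k+1)-2(k+2)t^2$. So \eqref{RN} is a rotating Nariai space for $1<t^2\leq2(k+1)/(k+2)$.

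For $t^2=k+1$ we get $\la=0$ and $a<0$. This is the near-horizon geometry of an extremal Myers--Perry black hole with equal angular momenta \cite{KL}. It is homogeneous, Ricci-flat and stably causal, and it is not a plane wave.
\end{exem}

\begin{exem}
On $\R^6$ consider
\[
g=2\,du\,\big(dv+e^{x_1}(\cos x_2\,dx_3+\sin x_2\,dx_4)\big)+\tfrac12e^{2x_1}du^2+|dx|^2 .
\]
It is Ricci-flat by \eqref{brink}. It is invariant under translations of $u,v,x_3,x_4$, under translations of $x_2$ combined with rotations of $(x_3,x_4)$, and under $(u,v,x_1)\mapsto(e^{-t}u,e^tv,x_1+t)$. So it is a left-invariant metric on a solvable Lie group. It has no closed causal curves, since $u$ increases along every causal direction other than $\pm\partial_v$. It is not a plane wave, since $D_xF\neq0$. Thus causality alone does not suffice, even on solvable groups.
\end{exem}

\end{document}
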